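\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2cm]{geometry}
\usepackage{titlesec}
\titleformat{\section}{\centering\normalfont\scshape}{\thesection.}{0.5em}{}
\usepackage{hyperref}

\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\lmax}{\lambda_{\max}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{detailed}{Theorem 1$'$}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{\bfseries\large THE SPECTRAL EDGE OF QUANTUM SPIN GLASSES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
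We locate the spectral edge of the quantum $p$-spin glass on $n$ spin-$1/2$ particles for all $1\le p\le n$, up to a relative error $O(1/p)$. It lies at $2/\sqrt{1-q}$, where $q$ is the average commutation sign of two terms of the Hamiltonian. For $1\ll p\ll\sqrt n$ the norm is therefore $(1+o(1))\sqrt{3n}/p$. This proves a conjecture of Basso, Chen and Dalzell, with the sharp constant; the previous upper bound was $O(\sqrt{n/p})$. At and above the threshold $p\sim\sqrt n$ we show that the whole spectrum converges to the support of the limiting density of states found by Erd\H{o}s and Schr\"oder. Below the threshold we compute the density of states on the exponential scale, from the Gaussian centre up to the edge.

\medskip\noindent\emph{Keywords.} Quantum spin glass, Ground state energy, $q$-Gaussian law, Large deviations

\smallskip\noindent{\bf AMS Subject Classification.} 60B20, 82D30
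\end{abstract}

\section{Introduction}

The quantum $p$-spin glass is a random linear combination of all products of $p$ Pauli matrices acting on $n$ qubits. Extending work of Keating, Linden and Wells \cite{KLW}, Erd\H{o}s and Schr\"oder \cite{ES} proved that its density of states has a phase transition. The limit is Gaussian for $p\ll\sqrt n$, semicircular for $p\gg\sqrt n$, and a compactly supported $q$-Gaussian law at the threshold; see \cite{BM} for almost sure convergence in the Gaussian case. Weak convergence, however, ignores any vanishing fraction of the $2^n$ energy levels. It does not exclude outliers, and in the Gaussian phase it does not give even the order of the ground state energy.

In the normalisation of \cite{ES}, matrix concentration inequalities bound the norm of the Hamiltonian by $O(\sqrt n)$. Lower bounds of order $\sqrt n/p$ were proved by Anschuetz, Chen, Kiani and King \cite{ACKK} and by Basso, Chen and Dalzell \cite{BCD}, who conjectured that this is the true order up to the threshold. The best upper bound we know of is $O(\sqrt{n/p})$ for $p\le\sqrt n/2$, due to Basu, Kothari and Midha \cite{BKM}. The optimum over product states is studied in \cite{AGK,Bh}. For the fermionic analogue, the Sachdev--Ye--Kitaev (SYK) model, the edge was determined in \cite{BKM} for $1\ll p\ll\sqrt n$ and by He \cite{He} for the remaining even orders. Swingle and Winer \cite{SW} have argued on physical grounds that the spin model behaves like the SYK model.

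Our first result is that the edge of the spin model agrees with the edge of the $q$-Gaussian law up to a factor $1+O(1/p)$, uniformly in $1\le p\le n$. This proves the conjecture of \cite{BCD} and identifies the constant as $\sqrt3$ for large $p$. We then turn to the rest of the spectrum. Whenever $p\to\infty$, the rescaled eigenvalues fill the interval between the two edges, so the phase transition of \cite{ES} holds for the spectrum as a set. In the Gaussian phase we also find the exponential order of the number of eigenvalues at every energy. The resulting $\arcsin^2$ profile is the one predicted for the SYK model in \cite{GV}; its Legendre transform is the SYK free energy established in \cite{He}. For fixed $p$ we determine the ground state energy only up to the factor $1+O(1/p)$, and we do not prove that it has a thermodynamic limit.

We use the moment method in the operator form introduced in \cite{BKM}; see also \cite{BKNPW}. The Hamiltonian is written as $A+A^*$, where $A$ satisfies the $q$-oscillator relation $AA^*=1+qA^*A$ up to an error. (The limiting oscillator appears as a transfer matrix in \cite{BNS}.) To see the edge, this error has to be controlled on polynomials of degree larger than $n$ in the couplings. The direct estimate bounds it by the degree times an eigenvalue of the matrix of commutation signs. For fermions the dominant such eigenvalue is negative and harmless, and the main positive contribution is treated in \cite{He} using the orthogonal symmetry of the Majorana operators. For spins there is a positive eigenvalue of order $p/n$, and the direct estimate gives an error of order $p$. The new ingredient of this paper is a recursion, Lemma \ref{lem:rec}, over a family of operators in which only $k$ of the $p$ Pauli factors are averaged. It reduces the error from $p$ to $1/p$.

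\section{Model and main results}

For $1\le p\le n$ let $J=(a_1,\dots,a_p,(i_1\dots i_p))$ run over the $N=3^p\binom np$ indices with $a_1,\dots,a_p\in\{1,2,3\}$ and $1\le i_1<\dots<i_p\le n$. The Hamiltonian is
\[
H=\frac1{\sqrt N}\sum_J\alpha_J\sigma_J,\qquad \sigma_J=\sigma_{i_1}^{(a_1)}\cdots\sigma_{i_p}^{(a_p)},
\]
where $\sigma_i^{(a)}$ is the $a$-th Pauli matrix on the $i$-th qubit. The real couplings $\alpha_J$ are always independent, centred and of variance one. Their laws may depend on $J$ and $n$. We write $\lmax$ for the largest eigenvalue of $H$, $\nu_n$ for its empirical eigenvalue distribution, and $\tr=2^{-n}\Tr$. The letters $c,C$ denote positive absolute constants, $(n)_k=n(n-1)\cdots(n-k+1)$, and $a_n\ll b_n$ means $a_n/b_n\to0$.

Any two of the $\sigma_J$ commute or anticommute. The average of the corresponding sign, and the edge that it predicts, are
\begin{equation}\label{eq:q}
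q=q_{n,p}=\binom np^{-1}\sum_{j=0}^p\Big(-\frac13\Big)^j\binom pj\binom{n-p}{p-j},\qquad R=\frac2{\sqrt{1-q}}.
\end{equation}
By Lemma \ref{lem:q} below, $R$ is of order $1+\sqrt n/p$, and $R=(1+O(p^2/n))\sqrt{3n}/p$ for $p\le\sqrt n$.

\begin{theorem}\label{thm:edge}
Let $1\le p\le n$ and let the couplings be standard Gaussian. Then
\begin{equation}\label{eq:main}
\max\{c,\,1-C\eta\}\,R\le\E\lmax\le\E\|H\|\le(1+C\eta)\,R,\qquad\text{where}\quad\eta=\frac1p\,e^{-p^2/(20n)}.
\end{equation}
\end{theorem}

In particular $\E\|H\|$ is of order $\sqrt n/p$ for all $p\le\sqrt n$. The dissipative quantum algorithm of \cite[Theorem 3.1]{BCD} reaches an expected energy of this order. It therefore attains a constant fraction of the optimum, uniformly in $1<p\le\sqrt n$.

The next theorem describes the whole spectrum, for general couplings.

\begin{theorem}\label{thm:spec}
Let $p=p_n\le n$ tend to infinity, and assume that
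\begin{equation}\label{eq:mom}
\sup_{n,J}\E\big[\alpha_J^2\log^2(1+|\alpha_J|)\big]<\infty .
\end{equation}
Then the Hausdorff distance between the spectrum of $H/R$ and $[-1,1]$ tends to zero in probability. Thus, in this sense,
\begin{enumerate}[(i)]
\item the spectrum of $pH/\sqrt n$ converges to $[-\sqrt3,\sqrt3]$ if $p\ll\sqrt n$;
\item the spectrum of $H$ converges to $[-2,2]$ if $p\gg\sqrt n$;
\item the spectrum of $H$ converges to $\big[-2/\sqrt{1-e^{-4\lambda/3}},\,2/\sqrt{1-e^{-4\lambda/3}}\big]$ if $p^2/n\to\lambda\in(0,\infty)$.
\end{enumerate}
\end{theorem}

The intervals in (ii) and (iii) are the supports of the limiting laws in \cite{ES}, whose parameter $\lambda$ should be read as $\lim p^2/n$. In case (i) the normal law is the centre of the following profile.

\begin{theorem}\label{thm:ldp}
Let $1\ll p\ll\sqrt n$, and assume that the $\alpha_J^2$ are uniformly integrable in $J$ and $n$. Then for every open interval $I$ that meets $(-1,1)$,
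\[
\frac{p^2}n\log\nu_n\Big(\frac{\sqrt{3n}}p\,I\Big)\longrightarrow-\frac32\inf_{y\in I\cap[-1,1]}\arcsin^2y\qquad\text{in probability.}
\]
\end{theorem}

Replacing $\arcsin y$ by $y$ gives the Gaussian weight $e^{-x^2/2}$ at the energy $x=\sqrt{3n}\,y/p$. At the other end, the number of levels within $\delta R$ of the ground state is $2^n\exp(-(3\pi^2/8+o(1))n/p^2)$, as first $n\to\infty$ and then $\delta\to0$.

\begin{remark}
For fixed $p$, Theorem \ref{thm:edge} shows that every limit point of $\E\lmax/\sqrt n$ equals $\sqrt3/p+O(p^{-2})$. The assumption $p\to\infty$ cannot be dropped from Theorem \ref{thm:spec}: for $p=1$ the qubits decouple, and Gaussian couplings give $\lmax/R\to\frac23\sqrt{2/\pi}$. We do not know whether \eqref{eq:mom} can be relaxed to uniform integrability of the $\alpha_J^2$.
\end{remark}

We shall compare $H$ with the $q$-Gaussian law $\mu_q$, $0\le q<1$. This is the spectral measure, in the first basis vector, of the Jacobi matrix with zero diagonal and off-diagonal entries $\sqrt{[j]_q}$, $j\ge1$, where $[j]_q=1+q+\dots+q^{j-1}$. By the theory of $q$-Hermite polynomials \cite{ISV}, it is the law of $2\cos\theta/\sqrt{1-q}$ when $\theta\in[0,\pi]$ has the density
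\begin{equation}\label{eq:dens}
\rho_q(\theta)=\frac2\pi\sin^2\theta\prod_{j\ge1}(1-q^j)\,|1-q^je^{2i\theta}|^2 .
\end{equation}

\section{Creation and annihilation operators}\label{sec:op}

In this section and the next the couplings are Gaussian, and we fix
\[
m=\lceil n/\eta\rceil,\qquad q_+=\max\{q,0\}.
\]

A \emph{letter} is a pair $(i,a)$ of a site $i\le n$ and a direction $a\in\{1,2,3\}$. Let $W_k$ be the set of ordered words of $k$ letters with distinct sites, so that $|W_k|=3^k(n)_k$. For a word $u$ let $\sigma_u$ be the product of its Pauli matrices, and define $\eps(u,v)=\pm1$ by $\sigma_u\sigma_v=\eps(u,v)\sigma_v\sigma_u$. This sign is symmetric, and it is multiplicative under concatenation in each argument. Each $\sigma_J$ comes from $p!$ words, so we may realise the Hamiltonian as
\[
H=|W_p|^{-1/2}\sum_{x\in W_p}g_x\sigma_x
\]
with independent standard Gaussians $g_x$.

We recall the construction of \cite{BKM}. Consider polynomials in $g=(g_x)$ with coefficients in the $2^n\times2^n$ matrices, with inner product $\langle\Phi,\Psi\rangle=\E\tr\Phi^*\Psi$. Let $\cH_j$ be the subspace spanned by the Hermite polynomials of total degree $j$, and let $\Omega\in\cH_0$ be the identity matrix. The operator $b_x=\sigma_x\,\partial/\partial g_x$ maps $\cH_j$ to $\cH_{j-1}$. Its adjoint is $b_x^*=\sigma_x(g_x-\partial/\partial g_x)$, and
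\begin{equation}\label{eq:ccr}
b_xb_y^*=\delta_{xy}+\eps(x,y)\,b_y^*b_x .
\end{equation}
Left multiplication by $H$ equals $A+A^*$, where $A=|W_p|^{-1/2}\sum_xb_x$. For an operator that preserves every $\cH_j$, we write $\|\cdot\|_m$ for its norm on $\cH_0\oplus\dots\oplus\cH_m$. The aim of this section is the following estimate.

\begin{prop}\label{prop:key}
There is an absolute constant $C_0$ such that for all $1\le p\le n$,
\[
\|AA^*-1-q_+A^*A\|_m\le C_0\eta .
\]
\end{prop}

For a real symmetric matrix $M$ indexed by $W_p$ put
\[
\Gamma(M)=\sum_{x,y\in W_p}M(x,y)\,b_x^*b_y .
\]
The map $\Gamma$ is linear and order preserving, and $\Gamma(1)=j$ on $\cH_j$. Hence $\|\Gamma(M)\|_m\le m\|M\|$.

We need three kinds of matrices on $\ell^2(W_k)$. The \emph{sign matrix} is $\cE_k(u,v)=\eps(u,v)/|W_k|$. For $S\subset\{1,\dots,k\}$, the orthogonal projection onto the functions of the subword $u_S$ is
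\begin{equation}\label{eq:Pi}
\Pi_S(u,v)=\frac{|W_{|S|}|}{|W_k|}\,\one\{u_S=v_S\}.
\end{equation}
Finally, $T_\delta=\E\Pi_S$, where the random set $S$ contains each position independently with probability $\delta$. For $k=p$, relation \eqref{eq:ccr} gives
\begin{equation}\label{eq:err}
AA^*-1-q_+A^*A=\Gamma(\cE_p-q_+\Pi_\emptyset).
\end{equation}
The next two lemmas are computations, which we defer to the appendix.

\begin{lemma}[The average sign]\label{lem:q}
Let $1\le k\le n$.
\begin{enumerate}[(i)]
\item $|q_{n,k}|\le e^{-2k^2/(3n)}$ and $1-q_{n,k}=\frac{4k^2}{3n}+O(k^4/n^2)$. In particular $1-q_{n,k}$ is of order $\min\{1,k^2/n\}$.
\item If $n\to\infty$ and $k^2/n\to\lambda\in[0,\infty]$, then $q_{n,k}\to e^{-4\lambda/3}$.
\item If $k\le n/6$, then $q_{n,k}>0$.
\end{enumerate}
\end{lemma}

\begin{lemma}[The sign matrix]\label{lem:sign}
Let $1\le k\le n$.
\begin{enumerate}[(i)]
\item $\cE_k\Pi_\emptyset=q_{n,k}\Pi_\emptyset$ and $\|\cE_k\|\le e^{-k^2/(6n)}$.
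\item If $k\le n/65$ and $\frac{3k}{2n}\le\delta\le1$, then
\[
\pm(\cE_k-q_{n,k}\Pi_\emptyset)\le\frac{3k}{2n\delta}\,e^{-2k^2/(3n)}\,T_\delta .
\]
\end{enumerate}
\end{lemma}

In view of \eqref{eq:err} and Lemma \ref{lem:sign}(ii), we have to estimate
\[
\tau_k=\|\Gamma(\Pi_S)\|_m,\qquad S\subset\{1,\dots,p\},\quad|S|=p-k .
\]
Here $k$ letters are averaged and the other $p-k$ are unrestricted. The number $\tau_k$ does not depend on the choice of $S$, because permuting the positions permutes the $g_x$ and leaves each $\sigma_x$ unchanged. Since $\Pi_S$ increases with $S$, we have $m=\tau_0\ge\tau_1\ge\dots\ge\tau_p$. The following lemma is the main step. It shows that the signs produced by the unrestricted letters can be removed at no cost.

\begin{lemma}[Recursion]\label{lem:rec}
Let $1\le k\le p$, and let $\kappa$ be a real symmetric matrix indexed by $W_k$ such that $-\kappa\le|W_k|\,\cE_k\le\kappa$. Write the words in $W_p$ as $tv$ with $t\in W_{p-k}$ and $v\in W_k$, and put
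\[
M(tv,t'v')=\frac1L\,\delta_{tt'}\,\kappa(v,v'),\qquad L=\frac{|W_p|}{|W_{p-k}|}.
\]
Then $\tau_k\le1+\|\Gamma(M)\|_m$.
\end{lemma}

\begin{proof}
Throughout the proof $s,t\in W_{p-k}$ and $u,v\in W_k$, and we set $b_{su}=0$ if $s$ and $u$ share a site. With $B_s=L^{-1/2}\sum_ub_{su}$ we have $\Gamma(\Pi_{\{1,\dots,p-k\}})=\sum_sB_s^*B_s$. An operator and its adjoint have the same norm, so $\tau_k$ is the supremum of $\|\sum_sB_s^*\psi_s\|^2$ over $j<m$ and $\psi_s\in\cH_j$ with $\sum_s\|\psi_s\|^2=1$. By \eqref{eq:ccr},
\[
\Big\|\sum_sB_s^*\psi_s\Big\|^2=1+\frac1L\sum_{s,t,u,v}\eps(su,tv)\,\langle b_{tv}\psi_s,\,b_{su}\psi_t\rangle .
\]
Now $\eps(su,tv)=\eps(s,t)\eps(s,v)\eps(t,u)\eps(v,u)$. In terms of $\xi_{st}(v)=\eps(s,v)\,b_{tv}\psi_s$, the last term is therefore
\begin{equation}\label{eq:cross}
\frac1L\sum_{s,t}\eps(s,t)\sum_{u,v}\eps(v,u)\,\langle\xi_{st}(v),\xi_{ts}(u)\rangle .
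\end{equation}
By hypothesis the matrix $(\eps(v,u))$ equals $\kappa^{1/2}Z\kappa^{1/2}$ for some $Z$ with $\|Z\|\le1$. By Cauchy--Schwarz, the inner sum in \eqref{eq:cross} is at most $\frac12(\kappa[\xi_{st}]+\kappa[\xi_{ts}])$ in absolute value, where $\kappa[\xi]=\sum_{v,v'}\kappa(v,v')\langle\xi(v),\xi(v')\rangle$. Thus \eqref{eq:cross} is bounded by
\[
\frac1L\sum_{s,t}\kappa[\xi_{st}]=\sum_s\langle\psi_s,\Gamma(D_sMD_s)\psi_s\rangle,
\]
where $D_s$ is the diagonal matrix whose entry at $tv$ is $\eps(s,v)$. The substitution $g\mapsto D_sg$ defines a unitary $U_s$ that preserves each $\cH_j$ and satisfies $U_s^*b_{tv}U_s=\eps(s,v)b_{tv}$. Hence $\Gamma(D_sMD_s)=U_s^*\Gamma(M)U_s$, and the last sum is at most $\|\Gamma(M)\|_m$.
\end{proof}

\begin{lemma}\label{lem:tau}
If $p\le n/65$ and $1\le k\le k_0=\min\{p,\lfloor\sqrt n\rfloor\}$, then $\tau_k\le62\,(n/k^2+me^{-k/64})$.
\end{lemma}

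\begin{proof}
Suppose first that $64\le k\le k_0$, and take $\delta=64/k$. By Lemmas \ref{lem:q}(iii) and \ref{lem:sign}(ii), we may apply Lemma \ref{lem:rec} with
\[
\kappa=|W_k|\Big(q_{n,k}\Pi_\emptyset+\frac{3k^2}{128n}\,T_\delta\Big).
\]
Let $S\subset\{1,\dots,k\}$ have $h$ elements, and let $\hat S=\{1,\dots,p-k\}\cup(p-k+S)$. By \eqref{eq:Pi}, the linear map $\kappa\mapsto M$ sends $|W_k|\Pi_S$ to $\gamma_h\Pi_{\hat S}$, where
\[
\gamma_h=\frac{(n)_h}{(n-p+k)_h}\le\Big(\frac n{n-p}\Big)^h\le e^{h/64}.
\]
We obtain $\tau_k\le1+q_{n,k}\tau_k+\frac{3k^2}{128n}\E[e^{h/64}\tau_{k-h}]$, where $h$ is binomial with parameters $(k,64/k)$. Since $k^2\le n$, Lemma \ref{lem:q}(i) gives $1-q_{n,k}\ge k^2/(3n)$. Therefore
\begin{equation}\label{eq:rec}
\tau_k\le\frac{3n}{k^2}+\frac9{128}\,\E\big[e^{h/64}\tau_{k-h}\big].
\end{equation}

Put $w_k=n(k+128)^{-2}+me^{-k/64}$ and $K=\max_{0\le k\le k_0}\tau_k/w_k$. For $k<64$ we have $\tau_k\le m\le e\,w_k$. For $k\ge64$ we use
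\[
\frac{3n}{k^2}\le27w_k,\qquad w_{k-h}\le e^{h/64}w_k,\qquad\E e^{h/32}\le\exp\big(64(e^{1/32}-1)\big)<8,
\]
so that \eqref{eq:rec} gives $\tau_k\le(27+\frac9{16}K)w_k$. Hence $K\le27+\frac9{16}K$, which implies $K\le62$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Note that $m\le2np\,e^{p^2/(20n)}$. If $p>n/65$, then Lemma \ref{lem:sign}(i) bounds the norm of \eqref{eq:err} by
\[
me^{-p^2/(6n)}\le2n^3e^{-p^2/(15n)}\eta\le C\eta .
\]
If $p\le n/65$, we use Lemma \ref{lem:sign}(ii) with $k=p$ and $\delta=1/2$. It gives
\[
\|\Gamma(\cE_p-q\Pi_\emptyset)\|_m\le\frac{3p}n\,e^{-2p^2/(3n)}\,\E\tau_h,
\]
where now $h$ is binomial with parameters $(p,1/2)$, and $q=q_+$. The probability that $h<p/4$ is at most $e^{-p/8}$. By monotonicity of $\tau_k$ and Lemma \ref{lem:tau} with $k=\lceil k_0/4\rceil$,
\[
\E\tau_h\le C\Big(\frac n{k_0^2}+me^{-k_0/256}\Big)\le C\Big(1+\frac n{p^2}\,e^{p^2/(20n)}\Big).
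\]
In the last step we used $p\le4k_0^2$, which implies $e^{-k_0/256}\le Cp^{-3}$. The norm of \eqref{eq:err} is thus at most $Cp^{-1}(p^2/n+e^{p^2/(20n)})e^{-2p^2/(3n)}\le C\eta$.
\end{proof}

\section{The spectral edge}

Proposition \ref{prop:key} gives an upper bound on the moments of $H$ and a lower bound on the norms of monic polynomials in $H$. Both are needed again in Section \ref{sec:dos}, so we include them in the statement. The passage to the edge follows the scheme of \cite{BKM}: high moments for the upper bound, and a trial vector combined with concentration for the lower bound. Concentration comes from the following known estimate (cf.\ \cite{ACKK}), whose short proof is in the appendix.

\begin{lemma}\label{lem:lip}
The quantities $\lmax$ and $\beta^{-1}\log\tr e^{\beta H}$, $\beta\ne0$, are Lipschitz functions of $(\alpha_J)$, and of $(g_x)$, with constant $(2/3)^{p/2}$.
\end{lemma}

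\begin{detailed}[Detailed version]
Let $1\le p\le n$ and let the couplings be standard Gaussian. For $k\le m$,
\begin{equation}\label{eq:upper}
\E\tr H^{2k}\le(1+C_0\eta)^k\int x^{2k}\,d\mu_{q_+}(x).
\end{equation}
If $C_0\eta<1$, then every real monic polynomial $Q$ of degree $k\le m$ satisfies
\begin{equation}\label{eq:lower}
\E\tr Q(H)^2\ge(1-C_0\eta)^k\prod_{j=1}^k[j]_{q_+}.
\end{equation}
Moreover \eqref{eq:main} holds, and $\mathbf P(|\lmax-\E\lmax|>t)\le2\exp(-(3/2)^pt^2/2)$ for $t>0$.
\end{detailed}

\begin{proof}
The tail bound is Gaussian concentration \cite[Chapter 5]{BLM} with Lemma \ref{lem:lip}. Write $[j]=[j]_{q_+}$ and $R_+=2/\sqrt{1-q_+}$. By Lemma \ref{lem:q}, $q\ne q_+$ only if $p>n/6$, and then $|q|\le C\eta$. So $R_+=(1+O(\eta))R$.

\emph{Upper bound.} Let $a_j$ be the norm of $A\colon\cH_j\to\cH_{j-1}$, with $a_0=0$. Proposition \ref{prop:key} gives $a_{j+1}^2\le1+C_0\eta+q_+a_j^2$, and hence $a_j^2\le(1+C_0\eta)[j]$ for $j\le m$. Expand $\E\tr H^{2k}=\langle\Omega,(A+A^*)^{2k}\Omega\rangle$ as a sum over Dyck paths. A path contributes at most the product of the $a_j^2$ over its steps $j-1\to j$. The same sum with the weights $[j]$ is the $2k$-th moment of $\mu_{q_+}$, which proves \eqref{eq:upper}. Taking $k=m$ and using $n/m\le\eta$, we find
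\[
\E\|H\|\le(2^n\E\tr H^{2m})^{1/(2m)}\le2^{\eta/2}(1+C_0\eta)^{1/2}R_+\le(1+C\eta)R .
\]

\emph{Lower bound.} Assume $C_0\eta<1$. Put $\psi_j=(A^*)^j\Omega\in\cH_j$ and $r_j=\|\psi_j\|/\|\psi_{j-1}\|$, with $r_0=0$. Since $\langle\psi_{j-1},A\psi_j\rangle=\|\psi_j\|^2$, we have $\|A\psi_j\|\ge r_j\|\psi_j\|$. Proposition \ref{prop:key} applied to $\psi_j$ now gives $r_{j+1}^2\ge1-C_0\eta+q_+r_j^2$. By induction $\psi_j\ne0$ and
\[
r_j^2\ge(1-C_0\eta)[j],\qquad j\le m .
\]
The component of $Q(A+A^*)\Omega$ in $\cH_k$ is $\psi_k$, so \eqref{eq:lower} follows.

The unit vector $\Psi=(m+1)^{-1/2}\sum_{j=0}^m\psi_j/\|\psi_j\|$ satisfies
\[
\langle\Psi,(A+A^*)\Psi\rangle=\frac2{m+1}\sum_{j=1}^mr_j\ge R_+\sqrt{1-C_0\eta}\,\Big(1-\frac1{(m+1)(1-q_+)}\Big)\ge(1-C\eta)R .
\]
Here we used $\sqrt{1-q_+^j}\ge1-q_+^j$ and $1-q_+\ge c/n$. The left side is at most $\E[\varphi^2\lmax]$, where $\varphi(g)=(\tr\Psi^*\Psi)^{1/2}$. We have $\E\varphi^2=1$, and the Gaussian logarithmic Sobolev inequality gives
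\[
\E\varphi^2\log\varphi^2\le2\E|\nabla\varphi|^2\le2\langle\Psi,\Gamma(1)\Psi\rangle\le2m .
\]
Let $Y=\lmax-\E\lmax$. By the variational formula for entropy and Gaussian concentration \cite[Chapters 4 and 5]{BLM}, for every $t>0$,
\[
t\,\E[\varphi^2Y]\le\E\varphi^2\log\varphi^2+\log\E e^{tY}\le2m+\tfrac12t^2(2/3)^p .
\]
Optimising over $t$ yields
\[
\E\lmax\ge(1-C\eta)R-2(2/3)^{p/2}\sqrt m .
\]
Since $R\ge c\sqrt n/p$ and $\eta^{-1}\le pe^{p/20}$, the last term is at most $Cp^{5/2}e^{3p/40}(2/3)^{p/2}\,\eta R\le C\eta R$. Thus $\E\lmax\ge(1-C\eta)R$. For $C\ge C_0$ this also holds when $C_0\eta\ge1$, because $\Tr H=0$.

It remains to prove $\E\lmax\ge cR$ when $p$ is below an absolute constant. The diagonal entry of $H$ at $s\in\{\pm1\}^n$ is a classical $p$-spin energy. Write it as $\sum_is_ih_i(s_1,\dots,s_{i-1})$ by grouping the terms according to their largest site, and choose successively $s_i=\pm1$ with $s_ih_i\ge0$. Given the earlier choices, $h_i$ is a centred Gaussian of variance $\binom{i-1}{p-1}/N$. These variances sum to $3^{-p}$ and are at most $3^{-p}p/n$. Hence $\E\lmax\ge\sum_i\E|h_i|\ge\sqrt{2/\pi}\,3^{-p/2}\sqrt{n/p}$, which suffices since $R\le C\sqrt n$.
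\end{proof}

\section{The density of states up to the edge}\label{sec:dos}

Let $F_\beta=\log\tr e^{\beta H}$ for real $\beta$, and let $F_\beta^G$ be the same quantity with Gaussian couplings. We pass from one to the other by Lindeberg's method, as was done for classical spin glasses in \cite{Ch} and for quantum ones in \cite{AGK}. This comparison and the asymptotics of \eqref{eq:dens} are proved in the appendix.

\begin{lemma}[Comparison with Gaussian couplings]\label{lem:lind}
If $T\ge1$ and $\phi$ is smooth with three bounded derivatives, then
\[
\big|\E\phi(F_\beta/T)-\E\phi(F^G_\beta/T)\big|\le C_\phi\,\frac{\beta^2}T\Big(\frac{|\beta|}{N^{1/4}}+\max_J\E\big[\alpha_J^2\,\one\{|\alpha_J|>N^{1/4}\}\big]\Big).
\]
\end{lemma}

\begin{lemma}\label{lem:asym}
As $q\uparrow1$ we have $(1-q)\log\prod_{j\ge1}(1-q^j)\to-\pi^2/6$, and, uniformly in $\theta\in[0,\pi]$,
\[
(1-q)\log\rho_q(\theta)\le-2(\theta-\pi/2)^2+o(1).
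\]
\end{lemma}

We shall also use two simple facts. First, $N\ge(3n/p)^p$, and the right side increases in $p\le n$; so $N$ grows faster than any power of $n$ when $p\to\infty$. Second, for Gaussian couplings Wick's formula gives
\begin{equation}\label{eq:wick}
\E\tr H^{2k}\le(2k-1)!!,\qquad\E\tr H^{2k+1}=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:ldp}]
Here $\eta\to0$ and $\ell=1/(1-q)=R^2/4=(1+o(1))\,3n/(4p^2)$, so that $1\ll\ell\ll m$. Let $V(y)=2\arcsin^2y$ on $[-1,1]$ and $V=\infty$ elsewhere; thus $V(\cos\theta)=2(\theta-\pi/2)^2$. Since $V$ is continuous and strictly convex on $[-1,1]$, its Legendre transform $V^*(b)=\max_y(by-V(y))$ is finite and differentiable. Let $\bar\mu_n$ be the expected density of states of $H/R$ with Gaussian couplings. For fixed $b\in\R$ put $\beta=b\ell/R$, so that $\beta^2=b^2\ell/4$.

\emph{Step 1: upper bound for $\bar\mu_n$.} Expand $\E\tr e^{\beta H}$ in powers of $\beta$. By \eqref{eq:wick}, the terms of degree above $2m$ sum to at most $\sum_{k>m}(\beta^2/2)^k/k!=o(1)$. For the other terms we use \eqref{eq:upper} and then Lemma \ref{lem:asym}:
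\begin{equation}\label{eq:lap}
\int e^{\ell by}\,d\bar\mu_n(y)\le o(1)+\int e^{(1+C_0\eta)\beta x}\,d\mu_q(x)\le e^{\ell(V^*(b)+o(1))}.
\end{equation}
By Chernoff's inequality, $\bar\mu_n$ satisfies the large deviation upper bound with speed $\ell$ and rate $V$. The upper bound in Varadhan's lemma \cite[Section 4.3]{DZ}, whose tail condition is supplied by \eqref{eq:lap}, then gives
\begin{equation}\label{eq:var}
\limsup_{n\to\infty}\frac1\ell\log\int_Be^{\ell f}\,d\bar\mu_n\le\sup_B\,(f-V)
\end{equation}
for every closed $B\subset\R$ and every continuous $f$ of at most linear growth.

\emph{Step 2: lower bound for $\bar\mu_n$.} We claim that for $|y_0|<1$ and every open interval $I\ni y_0$,
\begin{equation}\label{eq:claim}
\liminf_{n\to\infty}\frac1\ell\log\bar\mu_n(I)\ge-V(y_0).
\end{equation}
If this fails, we shall construct a polynomial that violates \eqref{eq:lower}. The construction is the classical one from Szeg\H{o}'s extremal problem \cite{Sz}.

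Suppose that $\bar\mu_n(I)\le e^{-\ell(V(y_0)+2\delta)}$ along a subsequence, for some $\delta>0$. After shrinking $I$ we may assume that $I\subset(-1,1)$ and $V\le V(y_0)+\delta$ on $I$. Let $\tilde V=V+\chi$, where $\chi$ is continuous, supported in $I$, not identically zero, and $0\le\chi\le\delta$. We use \eqref{eq:var} on $\R\setminus I$ and the assumed bound on $I$. Along the subsequence this gives
\begin{equation}\label{eq:var2}
\limsup\frac1\ell\log\int e^{\ell f}\,d\bar\mu_n\le\max_{[-1,1]}\,(f-\tilde V).
\end{equation}
Moreover,
\[
\omega=\frac1\pi\int_0^\pi\tilde V(\cos\theta)\,d\theta>\frac1\pi\int_0^\pi2(\theta-\pi/2)^2\,d\theta=\frac{\pi^2}6 .
\]
Fix $0<\zeta<\omega-\pi^2/6$. There is a real polynomial $s$ with $s(0)=1$ and
\[
\log|s(e^{i\theta})|^2\le\tilde V(\cos\theta)-\omega+\zeta\qquad\text{for all }\theta .
\]
Indeed, approximate the mean-zero function $\tilde V(\cos\theta)-\omega$ uniformly by a finite sum $2\sum_{j\ge1}c_j\cos j\theta$, and let $s$ be a Taylor polynomial of $\exp(\sum_jc_jz^j)$ of sufficiently high degree.

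Fix an integer $D>\deg s$. For $y=(z+z^{-1})/2$ set
\[
Q(y)=\big(z^Ds(1/z)\big)^{\lfloor\ell\rfloor}+\big(z^{-D}s(z)\big)^{\lfloor\ell\rfloor},\qquad
f(y)=\log\max\big\{|z^Ds(1/z)|^2,\,|z^{-D}s(z)|^2,\,e^{-\omega}\big\}.
\]
Then $Q$ is a real polynomial in $y$ of degree $k=D\lfloor\ell\rfloor$ with leading coefficient $2^k$. The function $f$ is continuous on $\R$, grows logarithmically, and satisfies $f\le\tilde V-\omega+\zeta$ on $[-1,1]$. Since $Q^2\le4e^\omega e^{\ell f}$, the bound \eqref{eq:var2} gives
\[
\limsup\frac1\ell\log\int Q^2\,d\bar\mu_n\le-\omega+\zeta<-\frac{\pi^2}6 .
\]
On the other hand, $k\le m$ for large $n$, and $(2/R)^2=1-q$. So \eqref{eq:lower} and Lemma \ref{lem:asym} give
\[
\int Q^2\,d\bar\mu_n=\E\tr Q(H/R)^2\ge(1-C_0\eta)^k\prod_{j=1}^k(1-q^j)\ge e^{-\ell(\pi^2/6+o(1))}.
\]
This contradiction proves \eqref{eq:claim}.

\emph{Step 3: the empirical measure.} By \eqref{eq:lap} and \eqref{eq:claim}, $\ell^{-1}\log\E e^{F_\beta^G}\to V^*(b)$. Lemma \ref{lem:lip} and Gaussian concentration show that $\log\E e^{F^G_\beta}-\E F^G_\beta$ and $\operatorname{Var}F^G_\beta$ both lie between $0$ and $\beta^2(2/3)^p=o(\ell)$. Hence $F^G_\beta/\ell\to V^*(b)$ in probability. Now apply Lemma \ref{lem:lind} with $T=\ell$. As $\beta^2/T=b^2/4$, uniform integrability gives
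\[
F_\beta/\ell\longrightarrow V^*(b)\qquad\text{in probability.}
\]
Every subsequence has a further subsequence along which, almost surely, this holds for all rational $b$. By convexity it then holds locally uniformly in $b$, so we may replace $R$ and $\ell$ by $\sqrt{3n}/p$ and $3n/(4p^2)$. Since $V^*$ is finite and differentiable, the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} applies. It yields the large deviation principle with speed $3n/(4p^2)$ and rate $V$ for the eigenvalue distribution of $pH/\sqrt{3n}$. The theorem follows, because $V$ has the same infimum over $I$ and over its closure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
We first locate the two extreme eigenvalues. For Gaussian couplings, Theorem 1$'$ and symmetry give $\lmax(\pm H)/R\to1$ in probability. Fix $K\ge1$, and take $T=Kn$ and $\beta=\pm Kn/R$. For any couplings,
\[
|F_\beta/T-\lmax(\pm H)/R|\le(\log2)/K .
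\]
We have $\beta^2/T\le CK\min\{p^2,n\}$. By \eqref{eq:mom}, the error in Lemma \ref{lem:lind} is therefore at most a constant times
\[
\frac{n^2}{N^{1/4}}+\frac{\min\{p^2,n\}}{\log^2N}\le o(1)+\frac{\min\{1,n/p^2\}}{\log^2(3n/p)} .
\]
This tends to zero, as one sees by treating $p\le n^{2/3}$ and $p>n^{2/3}$ separately. Since $K$ is arbitrary, $\lmax(\pm H)/R\to1$ in probability for general couplings too.

It remains to show that each fixed open subinterval of $(-1,1)$ contains an eigenvalue of $H/R$ with probability tending to one. Passing to a subsequence, we may assume that $p^2/n\to\lambda\in[0,\infty]$. If $\lambda=0$, the claim follows from Theorem \ref{thm:ldp}.

If $\lambda>0$, then $q\to q_\infty=e^{-4\lambda/3}<1$, and it suffices to show that $\nu_n\to\mu_{q_\infty}$ weakly in probability, since $\rho_{q_\infty}>0$ on $(0,\pi)$. This is the limit law of \cite{ES}, and in our setting it is obtained as follows. The norms $a_j$, $j\le m$, are bounded uniformly in $n$. In $\langle\Omega,(A+A^*)^k\Omega\rangle$ with fixed $k$, we may thus move every $A$ to the right by Proposition \ref{prop:key}, with total error $o(1)$. The lowering part of the Jacobi matrix of $\mu_{q_\infty}$ satisfies the same relation exactly, so the Gaussian model has the limiting moments of $\mu_{q_\infty}$. By \eqref{eq:wick}, Lemma \ref{lem:lip}, and Lemma \ref{lem:lind} with $T=1$, it follows that $F_\beta\to\log\int e^{\beta x}\,d\mu_{q_\infty}(x)$ in probability for every fixed $\beta$. This implies the required weak convergence.

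Statements (i)--(iii) now follow from Lemma \ref{lem:q}.
\end{proof}

\appendix
\section*{Appendix: Proofs of the auxiliary lemmas}

\begin{proof}[Proof of Lemma \ref{lem:q}]
By \eqref{eq:q}, $q_{n,k}=\E(-1/3)^X$, where $X$ is the size of the intersection of a fixed $k$-set with a uniformly random one. It is also the mean of $\eps(u,v)$ over $u\in W_k$ for any fixed $v\in W_k$, because each common site contributes the average sign $-1/3$.

(i) Hoeffding's comparison of sampling with and without replacement gives $\E3^{-X}\le(1-\frac{2k}{3n})^k$, which proves the first bound. The second follows from $|1-(-1/3)^X-\frac43X|\le\frac{16}9\binom X2$, together with $\E X=k^2/n$ and $\E\binom X2\le k^4/(2n^2)$.

(ii) For $0<\lambda<\infty$, $X$ converges in law to a Poisson variable of mean $\lambda$. The other two cases follow from (i).

(iii) Fix $v\in W_k$, and let $f(j)$ be the mean of $\eps(u,v)$ over $u\in W_j$. Then $f(0)=1$ and $f(1)=1-\frac{4k}{3n}\ge\frac12$. Multiplying $\sigma_u$ by an independent, uniformly chosen one-site Pauli matrix shows that
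\[
f(1)f(j)=\frac j{3n}f(j-1)+\frac{2j}{3n}f(j)+\Big(1-\frac jn\Big)f(j+1).
\]
If $j<k$ and $f(j)\ge f(j-1)/2>0$, it follows that $f(j+1)\ge(1-\frac{8k}{3n})f(j)\ge f(j)/2$. By induction $q_{n,k}=f(k)>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sign}]
The matrices $\cE_k$, $\Pi_\emptyset$ and $T_\delta\ge0$ commute with permutations of the $k$ positions, and the first two vanish on the orthogonal complement of the symmetric functions. We may therefore restrict to symmetric functions.

For a word $u$ of any length, let $u(i)\in\{0,1,2,3\}$ be its direction at the site $i$, with $u(i)=0$ if the site is unoccupied. Consider the functions
\[
G(u)=\prod_{i\in U}\chi_i(u(i))\prod_{l=1}^j\big(\one\{u(i_l)\ne0\}-\one\{u(i_l')\ne0\}\big).
\]
Here $U$ is a set of $r$ sites, each $\chi_i$ satisfies $\chi_i(0)=0=\sum_{a=1}^3\chi_i(a)$, the $2j$ sites $i_l,i_l'$ are distinct and outside $U$, and $j\le\min\{k-r,n-k\}$. These functions span the symmetric functions on $W_k$. To see this, split the dependence on each occupied site into its constant and mean-zero parts, which produces the set $U$. What remains is a function on the $(k-r)$-subsets of the other $n-r$ sites, and such functions are spanned by the products over $l$; see \cite{Fi}. We put $d=r+j$ and show that $G$ is an eigenfunction of both $\cE_k$ and $T_\delta$.

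In the average $(\cE_kG)(v)$ of $\eps(u,v)G(u)$ over $u$, only the words that occupy all of $U$ and exactly one site of each pair contribute. Each of these $2^j$ patterns has probability
\[
P_{r,j}=\frac{(k)_d}{(n)_d}\,\frac{(n-k)_j}{(n-d)_j}\le2^{-j}.
\]
Averaging over the direction at $i\in U$ gives $\frac23\chi_i(v(i))$. The two choices in the $l$-th pair together give $-\frac43(\one\{v(i_l)\ne0\}-\one\{v(i'_l)\ne0\})$. If $G(v)\ne0$, then $u$ and $v$ each occupy $k-d$ of the remaining $n-d-j$ sites. Hence $\cE_kG=e_{r,j}G$ with
\[
e_{r,j}=\Big(\frac23\Big)^r\Big(-\frac43\Big)^jP_{r,j}\;q_{n-d-j,\,k-d},
\]
where $q_{n',0}=1$. By Lemma \ref{lem:q}(i), $|e_{r,j}|\le(2/3)^de^{-2(k-d)^2/(3n)}$. Distinguishing $d\ge k/2$ from $d<k/2$ proves (i).

Next let $|S|=h$. Then $(\Pi_SG)(u)$ is the average of $G$ over all completions of $u_S$. It vanishes if $u_S$ misses a site of $U$, by averaging over the direction. It also vanishes if $u_S$ occupies both sites of a pair or, by antisymmetry, neither. Otherwise a completion has the value $G(u_S)$ if it avoids the $j$ partner sites, and the value $0$ if it does not. In all cases
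\[
(\Pi_SG)(u)=\frac{(n-k)_j}{(n-h)_j}\,G(u_S).
\]
The average of $G(u_S)$ over all $S$ of size $h$ is $G(u)\,(h)_d/(k)_d$; when $u$ occupies both sites of a pair, this holds by antisymmetry. For $h$ binomial with parameters $(k,\delta)$ we have $\E(h)_d=\delta^d(k)_d$, and only $h\ge d$ contributes. So $T_\delta G=t_{r,j}G$ with
\[
t_{r,j}=\E\Big[\frac{(h)_d}{(k)_d}\,\frac{(n-k)_j}{(n-h)_j}\Big]\ge\delta^d\,\frac{(n-k)_j}{(n-d)_j}.
\]
Using $(k)_d/(n)_d\le(k/n)^d$ and $(k-d)^2\ge k^2-2kd$, we obtain for $k\le n/65$
\[
\frac{|e_{r,j}|}{t_{r,j}}\le\Big(\frac{4k}{3n\delta}\,e^{4k/(3n)}\Big)^de^{-2k^2/(3n)}\le\Big(\frac{3k}{2n\delta}\Big)^de^{-2k^2/(3n)} .
\]
This proves (ii) on the eigenfunctions with $d\ge1$. Those with $d=0$ are the constants, on which $\cE_k-q_{n,k}\Pi_\emptyset$ vanishes.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lip}]
The gradient of $\beta^{-1}\log\tr e^{\beta H}$ has the entries $N^{-1/2}\Tr\varrho\,\sigma_J$, where $\varrho=e^{\beta H}/\Tr e^{\beta H}$. Let $\varrho'$ be the reduced density matrix of $\varrho$ on a given set of $p$ sites. By Parseval's identity, the sum of $(\Tr\varrho\,\sigma_J)^2$ over the $J$ supported on these sites is at most $2^p\Tr(\varrho')^2\le2^p$. The squared length of the gradient is therefore at most $2^p\binom np/N=(2/3)^p$. Letting $\beta\to\infty$ gives the claim for $\lmax$. Finally, the linear map $(g_x)\mapsto(\alpha_J)$ has norm one.
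\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lind}]
Let $t=|\beta|/\sqrt N$ and $Z=\tr e^{\beta H}$. Duhamel's formula and H\"older's inequality for Schatten norms give $|\partial^kZ/\partial\alpha_J^k|\le t^kZ$. For $k=1,2,3$, the $k$-th derivative of $\phi(F_\beta/T)$ in $\alpha_J$ is thus bounded by $C_\phi t^k/T$. Replace the couplings by Gaussians one at a time, and expand to second order around $\alpha_J=0$. The first two moments agree, so each replacement changes the expectation by at most
\[
C_\phi\frac{t^2}T\Big(\E\big[\alpha_J^2\min\{1,t|\alpha_J|\}\big]+t\Big).
\]
Split the expectation at $|\alpha_J|=N^{1/4}$ and sum over the $N$ indices.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:asym}]
For $|z|=1$ we have
\[
(1-q)\sum_{j\ge1}\log(1-q^jz)=-\sum_{l\ge1}\frac{(1-q)q^l}{1-q^l}\,\frac{z^l}l .
\]
The first fraction is at most $1/l$ and tends to $1/l$. So the right side converges to $-\sum_lz^l/l^2$, uniformly in $z$. The choice $z=1$ gives the first claim. The second follows from \eqref{eq:dens} and the Fourier series $\sum_{l\ge1}(1+2\cos2l\theta)/l^2=2(\theta-\pi/2)^2$ on $[0,\pi]$.
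\end{proof}

\end{document}
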